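\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{{\bf Multipliers of periodic points of algebraic functions, and Milnor's question in characteristic $p$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a separable rational function of degree $d \ge 2$ over a field of any characteristic. It is shown that at most $40d^{3+3n/4}$ of the $d^n+1$ fixed points of its $n$-th iterate have the same multiplier, unless $f$ preserves a power of a differential up to a constant. The exponent $3/4$ is also obtained for norms along the cycles of any algebraic function with irreducible iterates. The modular equation of the Rogers-Ramanujan continued fraction shows that the exponent in this general theorem cannot be less than $1/2$. The applications are an asymptotic formula for the number of distinct periodic points in characteristic $p$, an answer to Milnor's question on multipliers in characteristic $p>d$, and a proof that the periodic points of a non-exceptional rational function over a number field have unbounded tame ramification at almost every prime.
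\end{abstract}

\section{Introduction.}

Morton \cite{mor} has determined the periodic points of the algebraic function defined by
\begin{equation}
(y^4+2y^3+4y^2+3y+1)x^5=y(y^4-3y^3+4y^2-2y+1),
\label{eq:rr}
\end{equation}
the relation between the values $x=r(\tau)$ and $y=r(5\tau)$ of the Rogers-Ramanujan continued fraction. With three exceptions the finite periodic points are singular values of $r$. They generate class fields of infinitely many imaginary quadratic fields, and counting them gives a class number formula. Dynamically, the class numbers in this formula measure how many periodic points share a multiplier: the multiplier of a cycle lies in the quadratic field, so it is constant on a set of conjugates over that field.

This suggests two questions. How many periodic points of a general algebraic function can share a multiplier? And what keeps the periodic points of a general rational function out of such class fields? I give a bound for the first question which holds in all characteristics. Applied modulo a single prime, it answers the second. \medskip

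Let $k$ be an algebraically closed field. Let $g \in k[x,y]$ be irreducible, with $\partial g/\partial x \neq 0$ and $\partial g/\partial y \neq 0$, and put
$$d_1=\deg_y g, \qquad d_2=\deg_x g, \qquad d=\max(d_1,d_2).$$
It is assumed throughout that $d \ge 2$. On the smooth projective model $C$ of the curve $g=0$, the functions $x$ and $y$ have degrees $d_1$ and $d_2$.

A {\it regular $n$-cycle} is a sequence $(c_i)_{i \in \mathbb{Z}/n}$ of points of $C$, at which $x$ and $y$ are unramified, such that $y(c_i)=x(c_{i+1})$. The number $n$ need not be the minimal period. The points $a_i=x(c_i) \in \mathbb{P}^1(k)$ are said to lie on the cycle. Composing the corresponding branches of the algebraic function gives a germ fixing $a_0$, whose derivative is the {\it multiplier}. If $\phi \in k(C)^\times$ has no zero or pole among the $c_i$, its {\it norm} along the cycle is $\prod_i \phi(c_i)$. When the $a_i$ are finite, the multiplier is the norm of $dy/dx$.

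A {\it generic orbit} is a sequence $(x_i)_{i \in \mathbb{Z}}$ of transcendental elements in an extension field of $k$ with $g(x_i,x_{i+1})=0$. I call $g$ {\it stable} if $[k(x_0,x_n):k(x_0)]=d_1^n$ for every generic orbit and every $n \ge 1$. This says that the iterates of the algebraic function are irreducible. The equation $y=f(x)$ of a separable rational function is stable, and so is (\ref{eq:rr}) over $\mathbb{C}$. \bigskip

\noindent {\bf Theorem 1.1.} {\it Let $g$ be stable, and let $\phi \in k(C)^\times$ have degree at most $E$. Assume there is no identity
\begin{equation}
\phi^N=c\,\frac{u(y)}{u(x)}, \qquad N \ge 1, \ \ c \in k^\times, \ \ u \in k(z)^\times.
\label{eq:cob}
\end{equation}
Then for every $n \ge 1$ and $\lambda \in k^\times$, at most
$$A\, n^2 d^{3n/4}$$
points of $\mathbb{P}^1(k)$ lie on a regular $n$-cycle along which $\phi$ has norm $\lambda$. The constant $A$ depends only on $d$ and $E$. If $d_1 \neq d_2$, the factor $n^2$ can be omitted.} \bigskip

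The trivial bound is $2d^n$. If (\ref{eq:cob}) holds, then the norm along any $n$-cycle avoiding the zeros and poles of $u$ satisfies $\lambda^N=c^n$, so only $N$ values occur.

For a rational function the points can be counted with multiplicity. Write $f^n$ for the $n$-th iterate of $f$, and let $h_n(\lambda)$ be the number of fixed points of $f^n$ with multiplier $\lambda$, counted with multiplicity. The counterpart of the class number formula is
$$\sum_{\lambda \in k} h_n(\lambda)=d^n+1.$$
A {\it semi-invariant form} for $f$ is a nonzero $\omega=u(z)(dz)^N$, with $u \in k(z)$ and $N \ge 1$, such that $f^*\omega=c\,\omega$ for some $c \in k^\times$. \bigskip

\noindent {\bf Theorem 1.2.} {\it Let $f \in k(z)$ be separable of degree $d \ge 2$, with no semi-invariant form. Then
$$h_n(\lambda) \le 40\, d^{3+3n/4} \quad \textrm{for all } n \ge 1 \textrm{ and } \lambda \in k.$$
Hence the fixed points of $f^n$ have at least $d^{n/4-3}/40$ different multipliers, and the number of distinct points of minimal period $n$ is $d^n+O(d^{3+3n/4})$, with an absolute implied constant.} \bigskip

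The last assertion is of interest in characteristic $p$, where periodic points can have unbounded multiplicities. For $f=z+z^p$, which preserves $dz$, the iterate $f^{p^j}$ has only the two fixed points $0$ and $\infty$. Distinct periodic points in characteristic $p$ have been counted for maps coming from algebraic groups by Bridy \cite{br} and by Byszewski, Cornelissen and Houben \cite{bch}. I know of no earlier asymptotic formula for a map such as $z^2+1$ over $\overline{\mathbb{F}}_5$. \medskip

Call $f$ {\it exceptional} if $\pi \circ \tilde f=f \circ \pi$, where $G$ is $\mathbb{G}_m$ or an elliptic curve, $\tilde f: G \rightarrow G$ is a morphism, and $\pi: G \rightarrow \mathbb{P}^1$ is the quotient map by a finite group of automorphisms of the curve $G$. Up to conjugacy these are the power maps, the Chebyshev polynomials and their negatives, and the Latt\`es maps. \bigskip

\noindent {\bf Theorem 1.3.} {\it Let $f \in k(z)$ be separable of degree $d \ge 2$.}

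(a) {\it If $k=\overline{\mathbb{F}}_p$, the multipliers of $f$ all lie in one finite field if and only if $f$ has a semi-invariant form.}

(b) {\it If $k$ has characteristic $0$ or $p>d$, the multipliers of $f$ all lie in one finitely generated field if and only if $f$ is exceptional.} \bigskip

Milnor \cite{mi} asked whether a complex rational function is exceptional when its multipliers are all integers of one imaginary quadratic field. Ji and Xie \cite{jx} proved this, and Huguin \cite{hu} extended it to multipliers in any number field. Both proofs use repelling cycles in the complex Julia set, which have no counterpart over $\overline{\mathbb{F}}_p$. The new case of Theorem 1.3 is that of positive characteristic. The results of \cite{jx} and \cite{hu} just quoted follow from it by reduction modulo one prime. \medskip

The large orders of multipliers modulo $p$ force ramification in characteristic $0$. \bigskip

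\noindent {\bf Theorem 1.4.} {\it Let $K$ be a finite extension of $\mathbb{Q}_p$. Let $f \in K(z)$ have degree $d \ge 2$ and good reduction $\bar f$, where $\bar f$ is separable and has no semi-invariant form over $\overline{\mathbb{F}}_p$. There are constants $\kappa=\kappa(d)>0$ and $j=j(K)$ with the following property. For every large $n$ there is an integer $m \ge \kappa d^{n/8}$, prime to $p$, which divides the absolute ramification index of the field generated over $K$ by the fixed points of $f^{nmp^j}$.

In particular, if $f$ is a non-exceptional rational function of degree at least $2$ over a number field, then at all but finitely many primes its periodic points have unbounded tame ramification indices.} \bigskip

By contrast, the compositum of all the class fields in \cite{mor} has bounded tame ramification at every prime. Periodic points in abelian extensions of a fixed number field have been studied by global methods; see Dvornicich and Zannier \cite{dz} and Ferraguti and Pagano \cite{fp}. The obstruction in Theorem 1.4 is local, and it also applies when the base field varies with bounded degree. \medskip

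Theorem 1.1 is a quantitative algebraic version of the theorem of Liv\v{s}ic \cite{li}, that a H\"older cocycle over a transitive hyperbolic system is a coboundary if it is trivial on all closed orbits. To prove it I cut a cycle into two arcs, so that cycles of norm $\lambda$ become intersection points of two curves in $3$-space. Space curves which meet often lie on a common surface of small degree. That principle goes back at least to Diaz \cite{di}, and I use it in the form familiar from the polynomial method of Guth and Katz \cite{gk}. The main step, in Section 3, is to show that such a surface forces (\ref{eq:cob}). The count is carried out in Section 4, and Theorems 1.3 and 1.4 are proved in Sections 5 and 6.

Theorems 1.2--1.4 are proved only for rational functions. For a multi-valued function, many cycles may pass through the same few points (see Bella\"iche \cite{be} on finite invariant sets), and Theorem 1.1 does not control this. I also do not know the best exponent between $1/2$ and $3/4$.

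\section{Generic orbits.}

In Sections 2--4, $g$ is stable. For a generic orbit put $F_{i,j}=k(x_i,\dots,x_j)$, and let $F$ be the union of these fields. \bigskip

\noindent {\bf Lemma 2.1.} (a) {\it If $(x_i')$ is another generic orbit, then $x_i \mapsto x_i'$ defines a $k$-isomorphism between the fields generated by the two orbits.}

(b) {\it The field $F_{0,n}$ equals $k(x_0,x_n)$. It has degree $d_1^{n-i}d_2^i$ over $k(x_i)$, for $0 \le i \le n$, and degree $d_1^{n-1-i}d_2^i$ over $k(x_i,x_{i+1})$, for $0 \le i<n$.}

(c) {\it For $i \le j$ we have $F_{i-1,j} \cap F_{i,j+1}=F_{i,j}$.} \medskip

\noindent {\it Proof.} Each step $F_{i,j+1}/F_{i,j}$ has degree at most $d_1$. Stability forces equality at every step, and also gives $F_{0,n}=k(x_0,x_n)$. Thus $g(x_j,Y)$ is irreducible over $F_{i,j}$ whenever $i \le j$. This proves (a) on each $F_{i,j}$, by induction on $j$, and hence on $F$.

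The field $k(x_i,x_{i+1})$ has degree $d_1$ over $k(x_i)$ and degree $d_2$ over $k(x_{i+1})$. The degrees in (b) follow by induction on $i$.

Finally, $1,x_{j+1},\dots,x_{j+1}^{d_1-1}$ is a basis of $F_{i,j+1}/F_{i,j}$ which remains independent over $F_{i-1,j}$. This gives (c). $\square$ \bigskip

\noindent {\bf Lemma 2.2.} {\it Let $(c_i)$ be a regular $n$-cycle, and let $t$ be a local parameter at $a_0$. There is a generic orbit $x_i(t) \in k((t))$ for which the point $(x_i(t),x_{i+1}(t))$ of $C$ specializes to $c_i$ at $t=0$, and
$$x_{i+n}(t)=x_i(\gamma(t)), \qquad \gamma(t)=\mu t+\cdots \in k[[t]], \ \ \mu \neq 0.$$
In particular, for each $m \ge 1$ there is a place of $F_{0,m}$ at which $(x_i,x_{i+1})$ specializes to $c_i$, for $0 \le i<m$.} \medskip

\noindent {\it Proof.} Let $x_0(t)$ be the expansion of the coordinate function at $a_0$. As $x$ is unramified at $c_0$, this $k[[t]]$-point of $\mathbb{P}^1$ lifts uniquely to a $k[[t]]$-point of $C$ specializing to $c_0$. Applying $y$ gives $x_1(t)$. Continue forward in this way, and backward with the roles of $x$ and $y$ exchanged.

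Every step is an isomorphism of completed local rings, so $x_n(t)=x_0(\gamma(t))$ with $\gamma$ as stated. Uniqueness of the lifts gives the formula for all $i$. The last assertion follows from Lemma 2.1(a). $\square$ \bigskip

Fix $\phi \in k(C)^\times$ of degree at most $E$, and set
$$\Phi_m=\prod_{i=0}^{m-1}\phi(x_i,x_{i+1}) \in F_{0,m}.$$
By Lemma 2.1(b), the degrees of $x_0$ and $x_m$ in the function field $F_{0,m}$ are at most $d^m$, while
\begin{equation}
\deg \Phi_m \le E\sum_{i=0}^{m-1}d_1^{m-1-i}d_2^i \le
\begin{cases} Emd^m & \textrm{always},\\ Ed^m & \textrm{if } d_1 \neq d_2. \end{cases}
\label{eq:deg}
\end{equation}

\section{Relations of small degree.}

\noindent {\bf Proposition 3.1.} {\it Assume that some regular cycle avoids the zeros and poles of $\phi$. Let $P \in k[X,Y,Z]$ be nonzero, of degree at most $D$ in each variable, and suppose that for some $s \ge 1$
$$P(x_0,x_s,\Phi_s)=0 \quad \textrm{and} \quad d^s>(2d+E)D^2.$$
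Then $\phi$ satisfies an identity (\ref{eq:cob}).} \medskip

\noindent {\it Proof.} We may assume that $P$ is irreducible. By Lemma 2.1(b), a nonzero polynomial in $X,Y$ which vanishes at $(x_0,x_s)$ has degree at least $d^s>D$ in one of its variables. So $r=\deg_Z P \ge 1$. Also $P$ is not a multiple of $Z$, since $\Phi_s \neq 0$. \medskip

{\it Step 1. The surface $P=0$ is carried into itself.} Let $((\xi,\xi'),(\eta,\eta'))$ be the generic point of $C \times C$, and put $\phi_1=\phi(\xi,\xi')$ and $\phi_2=\phi(\eta,\eta')$. Consider the resultant of two polynomials of degree $r$ in $Z$:
$$R=\textrm{Res}_Z\Big(P(\xi,\eta,Z),\ \phi_1^r\,P(\xi',\eta',Z\phi_2/\phi_1)\Big).$$
This is a polynomial of degree at most $D^2$ in each of $\xi,\xi',\phi_1,\eta,\eta',\phi_2$. Let $\Delta$ be the sum of the pole divisors of $x$, $y$ and $\phi$ on $C$, so that $\deg \Delta \le 2d+E$. Then $R$ is a global section of $\mathcal{O}(D^2\Delta) \boxtimes \mathcal{O}(D^2\Delta)$ on $C \times C$.

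Let $\Gamma \subset C \times C$ be the curve with generic point $((x_0,x_1),(x_s,x_{s+1}))$. Shifting the given relation by one step, as Lemma 2.1(a) allows, yields
$$P\left(x_1,\,x_{s+1},\,\Phi_s\,\frac{\phi(x_s,x_{s+1})}{\phi(x_0,x_1)}\right)=0.$$
So at the generic point of $\Gamma$ the two polynomials have the common root $\Phi_s$, and $R$ vanishes on $\Gamma$.

If $R$ were nonzero, both projections $\Gamma \rightarrow C$ would have degree at most $D^2\deg\Delta<d^s$. But the function field of $\Gamma$ is $F_{0,s+1}$, and by Lemma 2.1(b) these degrees are $d_1^s$ and $d_2^s$. Hence $R=0$ on all of $C \times C$.

Consequently there is an element $\psi \neq 0$ of the algebraic closure $\Omega$ of $k(C \times C)$ for which
$$P(\xi,\eta,\psi)=0, \qquad P(\xi',\eta',\theta\psi)=0, \qquad \theta=\phi_2/\phi_1.$$
The polynomial $P$ is irreducible over $k(X,Y)$, and $\Omega$ is algebraic over both $k(\xi,\eta)$ and $k(\xi',\eta')$. So there is a $k$-automorphism $\sigma$ of $\Omega$ with
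$$\sigma\xi=\xi', \qquad \sigma\eta=\eta', \qquad \sigma\psi=\theta\psi.$$

{\it Step 2. Taking a norm.} The sequences $\xi_i=\sigma^i\xi$ and $\eta_i=\sigma^i\eta$ are generic orbits. By Lemma 2.1(a) we may identify the first with $(x_i)$, and the field it generates with $F$. Let $F'$ be the field generated by the second. These fields are algebraically independent over the algebraically closed field $k$, hence linearly disjoint. Their compositum $L$ satisfies $\sigma L=L$.

Let $\rho$ be the degree, and $\nu \neq 0$ the constant term, of the monic minimal polynomial of $\psi$ over $L$. The automorphism $\sigma$ takes this polynomial to the minimal polynomial of $\theta\psi$, and $\theta \in L$. Therefore $\sigma\nu=\theta^\rho\nu$. Iterating, we get
\begin{equation}
\sigma^n\nu=\left(\frac{\Phi_n'}{\Phi_n}\right)^{\rho}\nu, \qquad \Phi_n'=\prod_{i=0}^{n-1}\phi(\eta_i,\eta_{i+1}).
\label{eq:nu}
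\end{equation}

{\it Step 3. Separating the variables.} Take a regular $n$-cycle along which $\phi$ has a norm $\lambda \in k^\times$. Lemma 2.2 embeds $F'$ in $k((t))$. By linear disjointness this extends to an embedding of $L$ in $F((t))$.

Under this embedding $\sigma^n$ acts by applying $\sigma^n$ to the coefficients and replacing $t$ by $\gamma(t)$; it suffices to check this on $F$ and on $F'$. Moreover $\Phi_n'=\lambda+O(t)$. Let $wt^e$, with $w \in F^\times$, be the leading term of $\nu$. Comparing leading terms in (\ref{eq:nu}) gives
$$\sigma^n(w)\,\Phi_n^\rho=cw, \qquad c=\lambda^\rho\mu^{-e} \in k^\times.$$

Put $\phi_0=\phi(x_0,x_1)$ and $w_i=\sigma^i(w)\Phi_i^\rho$, where $\Phi_0=1$. Then $w_{i+1}=\sigma(w_i)\phi_0^\rho$ and $w_n=cw_0$. Multiplying these relations shows that $u=(w_0w_1\cdots w_{n-1})^{-1}$ satisfies
\begin{equation}
\phi_0^{N}=c\,\frac{\sigma u}{u}, \qquad N=\rho n.
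\label{eq:u}
\end{equation}

{\it Step 4. The element $u$ lies in $k(x_0)$.} We have $u \in F_{i,j}$ for some $i \le 0 \le j$. If $j \ge 1$, then (\ref{eq:u}) gives $\sigma u \in F_{i,j}$, so that $u \in F_{i-1,j-1}$. Lemma 2.1(c) then gives $u \in F_{i,j-1}$. Thus we may take $j=0$.

If now $i \le -1$, then $u=c\,\phi_0^{-N}\sigma u \in F_{i+1,1}$, and Lemma 2.1(c) gives $u \in F_{i+1,0}$. Thus we may take $i=0$ as well, and (\ref{eq:u}) is the identity (\ref{eq:cob}). $\square$

\section{Counting periodic points.}

\noindent {\it Proof of Theorem 1.1.} Take any nonempty finite set of $H$ points of the kind being counted. For each of them choose a regular $n$-cycle of norm $\lambda$, indexed so that the given point is $a_0$. After a linear fractional change of coordinate we may assume that $\infty$ lies on none of these cycles. This changes neither the degrees nor the hypotheses.

Put $B=2+En$, or $B=2+E$ if $d_1 \neq d_2$, and put $J=4(2d+E)B$. We will show that
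\begin{equation}
H \le M:=2B^{3/2}(d^2J)^{1/4}\,d^{3n/4},
\label{eq:M}
\end{equation}
which implies the theorem. Let $m$ be the largest integer with $d^{n-2m}>J$, so that
\begin{equation}
J<d^{n-2m} \le d^2J.
\label{eq:m}
\end{equation}

If $m \le 0$, then $d^n \le d^2J$. By Lemma 2.2 our cycles give $H$ distinct zeros of the nonzero function $x_n-x_0 \in F_{0,n}$. Hence $H \le 2d^n \le M$.

Now let $m \ge 1$, and put $s=n-m$ and $D=\lceil\sqrt{Bd^m}\,\rceil$. By (\ref{eq:deg}), the $(D+1)^3$ functions
$$x_0^{\,i}\,x_m^{\,j}\,\Phi_m^{\,l}, \qquad 0 \le i,j,l \le D,$$
have their poles bounded by one effective divisor of $F_{0,m}$, of degree at most $DBd^m \le D^3$. They therefore span a space of dimension at most $D^3+1$. So there is a nonzero polynomial $P$, of degree at most $D$ in each variable, with
\begin{equation}
P(x_0,x_m,\Phi_m)=0.
\label{eq:P}
\end{equation}

Consider the function
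$$W=P(x_s,x_0,\lambda/\Phi_s) \in F_{0,s}.$$
By (\ref{eq:m}) we have $d^s>Jd^m \ge (2d+E)D^2$. If $W$ were zero, Proposition 3.1 would apply to the polynomial $Z^DP(Y,X,\lambda/Z)$, and would give (\ref{eq:cob}). Hence $W \neq 0$. By (\ref{eq:deg}) and (\ref{eq:m}),
\begin{equation}
\deg W \le DBd^s \le 2B^{3/2}d^{\,n-m/2} \le M.
\label{eq:W}
\end{equation}

Take one of the chosen cycles, and let $\alpha=\prod_{0 \le i<m}\phi(c_i)$. Specializing (\ref{eq:P}) along the arc $c_0,\dots,c_{m-1}$ gives $P(a_0,a_m,\alpha)=0$. The remaining arc $c_m,\dots,c_{n-1}$ gives a place of $F_{0,s}$ at which
$$x_0=a_m, \qquad x_s=a_0, \qquad \Phi_s=\lambda/\alpha.$$
So $W$ vanishes at this place. Different points $a_0$ give different places, and (\ref{eq:M}) follows from (\ref{eq:W}). $\square$ \bigskip

\noindent {\it Proof of Theorem 1.2.} The fixed points of $f^n$ with multiplier $0$ are simple, and each lies on a cycle through one of the at most $2d-2$ critical points. Thus $h_n(0) \le (2d-2)n$, which is within the stated bound.

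Let $\lambda \neq 0$ and $h_n(\lambda)>0$. Choose the coordinate so that $\infty$ is not fixed by $f^n$. We follow the preceding proof for the curve $y=f(x)$ and the function $\phi=f'$. An identity (\ref{eq:cob}) would make $u^{-1}(dz)^N$ semi-invariant, so there is none. Here $d_1=1$ and we may take $E=2d$. Then $B \le 3d$ and $J \le 48d^2$, whence
$$2M \le 55\,d^{5/2+3n/4} \le 40\,d^{3+3n/4}.$$
It suffices to prove $h_n(\lambda) \le 2M$. If $m \le 0$, this follows from $d^n+1 \le M$.

If $m \ge 1$, then $W$ is the nonzero rational function
$$W(z)=P\left(f^s(z),\ z,\ \frac{\lambda}{(f^s)'(z)}\right).$$
On the other hand, substituting $f^s(z)$ for $x_0$ in (\ref{eq:P}) gives
$$0=P\left(f^s(z),\ f^n(z),\ \frac{(f^n)'(z)}{(f^s)'(z)}\right).$$
Let $b$ be a fixed point of $f^n$ with multiplier $\lambda$ and multiplicity $l$. All the arguments of $P$ in these two formulas are regular at $b$. So in the local ring at $b$, the function $W$ belongs to the ideal generated by $f^n(z)-z$ and $(f^n)'(z)-\lambda$.

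The first generator has order $l$. The second has order at least $1$. If $l \ge 2$, then $\lambda=1$, and the second is the derivative of the first. Hence
$$\textrm{ord}_b\,W \ge \max(1,l-1) \ge l/2.$$
Summing over $b$ gives $h_n(\lambda) \le 2\deg W \le 2M$.

The lower bound for the number of multipliers now follows from $\sum h_n(\lambda)=d^n+1$. A multiple fixed point has multiplier $1$, so $f^n$ has at least $d^n+1-h_n(1)$ distinct fixed points. At most $\sum_{i \le n/2}(d^i+1)=O(d^{n/2})$ of these have minimal period less than $n$. $\square$ \bigskip

\noindent {\bf Example 1.} Let $g$ be given by (\ref{eq:rr}), over $\mathbb{C}$. Take a generic orbit and a valuation $v$ of $F_{0,n}$, trivial on $\mathbb{C}$, with $v(x_n)=1$. Equation (\ref{eq:rr}) gives $v(x_i)=5^{i-n}$, so $x_0$ has degree $5^n$ over $\mathbb{C}(x_n)$. It follows that $F_{0,n}=\mathbb{C}(x_0,x_n)$. Since $d_1=d_2$, the functions $x_0$ and $x_n$ have the same degree in this field. Thus $g$ is stable.

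The function $r$ is an unramified covering from the upper half-plane to the sphere minus the cusps, with group $\Gamma(5)$. So an $n$-cycle through $r(\tau)$ is regular, and its return germ is given by an integral matrix of determinant $5^n$ fixing $\tau$. By stability no power of this matrix is scalar. The multiplier is a ratio of its two eigenvalues. It is therefore a number of absolute value $1$ in the imaginary quadratic field $\mathbb{Q}(\tau)$, and is not a root of unity.

The trace of the matrix is less than $2 \cdot 5^{n/2}$ in absolute value, so only $O(5^{n/2})$ multipliers occur. By \cite[Section 2 and Theorem 1.1]{mor}, there are $2 \cdot 5^n-4$ points $r(\tau)$ on $n$-cycles. Hence some multiplier is shared by at least a constant times $5^{n/2}$ points.

By the same theorem, infinitely many fields $\mathbb{Q}(\tau)$ occur. If $dy/dx$ satisfied (\ref{eq:cob}), we could choose two cycles which avoid the zeros and poles of $u$ and belong to different fields. Their multipliers would have a common power. This power would be rational, and so equal to $\pm 1$, which is impossible. Thus Theorem 1.1 applies to $dy/dx$, and its exponent $3/4$ cannot be replaced by a number less than $1/2$.

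\section{Milnor's question.}

The following lemma is the classification of maps with parabolic orbifold, which is well known over $\mathbb{C}$ (see \cite{dh}, \cite{mi}). I include the proof because it is needed in characteristic $p$. Let $m_a$ denote the ramification index of $f$ at $a$. \bigskip

\noindent {\bf Lemma 5.1.} {\it Let $k$ have characteristic $0$ or $p>d$, and let $f \in k(z)$ have degree $d \ge 2$. The following are equivalent.}

(i) {\it $f$ has a semi-invariant form.}

(ii) {\it There is a function $\nu:\mathbb{P}^1(k) \rightarrow \{1,2,3,4,6,\infty\}$, equal to $1$ outside a set of at most four points, such that}
$$\sum_a\left(1-\frac{1}{\nu(a)}\right)=2 \quad \textit{and} \quad \nu(f(a))=m_a\nu(a) \ \textit{for all } a.$$

(iii) {\it $f$ is exceptional.} \medskip

\noindent {\it Proof.} Assume (i), and put $e(a)=1+\textrm{ord}_a(\omega)/N$. Since all ramification is tame,
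$$e(a)=m_a\,e(f(a)), \qquad \sum_a(1-e(a))=2.$$
If $a$ has infinitely many iterated preimages, then $e=1$ at one of them. In this case $1/e(a)$ is a product of ramification indices.

Otherwise $a$ lies in a finite set $S$ with $f^{-1}(S) \subseteq S$. Counting shows that $f$ permutes $S$ and is totally ramified there. So $e(a)=d^je(a)$ for some $j \ge 1$, and $e(a)=0$.

Thus $\nu=1/e$ takes its values in $\{1,2,3,\dots,\infty\}$. The sum formula leaves only the following possibilities for the values different from $1$:
\begin{equation}
(\infty,\infty), \ (2,2,\infty), \ (2,2,2,2), \ (3,3,3), \ (2,4,4), \ (2,3,6).
\label{eq:sig}
\end{equation}
This proves (ii). \medskip

Assume (ii). By the argument just given, the finite values of $\nu$ are products of ramification indices. Their least common multiple $N$ is therefore nonzero in $k$. Choose $\omega=u(dz)^N$ with $\textrm{ord}_a\,\omega=N(1/\nu(a)-1)$ for all $a$; this is possible because these integers add up to $-2N$. The forms $f^*\omega$ and $\omega$ have the same divisor, so $f^*\omega=c\,\omega$.

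Let $Y$ be the smooth projective curve $w^N=u(z)$. Its ramification index over $a$ is $\nu(a)$ if this is finite, and $1$ otherwise. Hence $Y$ is an irreducible cyclic cover of degree $N$. The differential $w\,dz$ has no zeros on $Y$, and it has simple poles exactly over the points with $\nu=\infty$. By (\ref{eq:sig}) there are either no poles or two. So the complement $G$ of the poles is a curve of genus $1$ or is $\mathbb{G}_m$. The map
$$\tilde f(z,w)=\big(f(z),\ c^{1/N}w/f'(z)\big)$$
lifts $f$ to $Y$ and takes $G$ into $G$. This proves (iii). \medskip

Finally, assume (iii). The invariant differential of $G$ is multiplied by a root of unity under each element of the finite group. It is multiplied by a nonzero constant under $\tilde f$, which is separable because $f$ and $\pi$ are. A power of this differential therefore descends to a semi-invariant form. $\square$ \bigskip

For fixed $d$, condition (ii) is a first-order statement about the coefficients of $f$. By Chevalley's theorem it is a constructible condition, and a constructible set which misses the generic point of an integral Noetherian scheme misses a nonempty open set. This gives the following. \bigskip

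\noindent {\bf Corollary 5.2.} {\it Let $R$ be a finitely generated domain of characteristic $0$ or $p>d$, and let $f$ be a non-exceptional function of degree $d \ge 2$ over its fraction field. After inverting a nonzero element of $R$, the function $f$ has good separable reduction at every maximal ideal, and no reduction has a semi-invariant form.} \bigskip

\noindent {\it Proof of Theorem 1.3.} Suppose that $f^*\omega=c\,\omega$. A fixed point of $f^n$ which is not a zero or pole of $\omega$ has a multiplier satisfying $\lambda^N=c^n$. Only finitely many cycles remain. So all multipliers lie in the field generated by $c^{1/N}$, the $N$-th roots of unity, and finitely many further elements. This field is finite if $k=\overline{\mathbb{F}}_p$. With Lemma 5.1, this proves the ``if'' parts of (a) and (b).

If $f$ has no semi-invariant form, it has infinitely many different multipliers, by Theorem 1.2. This completes (a).

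For (b), suppose that $f$ is not exceptional, and that its coefficients and multipliers lie in a finitely generated field $K$. Choose an integrally closed, finitely generated domain $R$ with fraction field $K$, over which the conclusion of Corollary 5.2 holds.

The fixed point scheme of $f^n$ is finite and locally free of rank $d^n+1$ over $R$, and the multiplier is a regular function on it. The characteristic polynomial $\chi_n(T) \in R[T]$ of this function is monic, and its roots in any fibre are the multipliers of the fixed points of $f^n$ in that fibre. By assumption $\chi_n$ splits over $K$. Since $R$ is integrally closed, it splits over $R$.

Reducing at a maximal ideal, we obtain a function all of whose multipliers lie in the finite residue field. By (a) it has a semi-invariant form, contrary to the choice of $R$. $\square$ \bigskip

\noindent {\bf Example 2.} Let $f=z^2+b$ in characteristic different from $2$, and suppose that (ii) holds. Then $\nu(\infty)=\infty$ and $\nu(b)=2\nu(0)$. In the case $(\infty,\infty)$ of (\ref{eq:sig}) this forces $b=0$. In the case $(2,2,\infty)$ we have $b \neq 0$, and $\nu=2$ at $b$, $-b$ and $b^2+b$, which forces $b=-2$.

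Hence, for every prime $p \ge 5$, the polynomial $z^2+1$ has $2^n+O(2^{3n/4})$ distinct points of minimal period $n$ in $\overline{\mathbb{F}}_p$, uniformly in $p$.

\section{Ramification of periodic points.}

Let $K$ be a finite extension of $\mathbb{Q}_p$, and normalize the valuation by $v(p)=1$. Choose $j \ge 1$ so that
\begin{equation}
v\big(\epsilon^{p^{j-1}}-1\big)>1
\label{eq:j}
\end{equation}
for every $\epsilon$ in an unramified extension of $K$ with $v(\epsilon-1)>0$. This is possible because $v(\epsilon^p-1) \ge \min(1+v(\epsilon-1),\,p\,v(\epsilon-1))$.

The quotient of iterates used in the next proof is a device of Lubin \cite{lu}. Periods of the shape $nmp^j$ are those in the theorem of Morton and Silverman \cite{ms}; see also Lindahl and Rivera-Letelier \cite{lr} for the location of such cycles. \bigskip

\noindent {\bf Lemma 6.1.} {\it Let $f \in K(z)$ have degree at least $2$ and good reduction. Suppose that $\bar f^n$ has a fixed point whose multiplier has order $m>1$ in $\overline{\mathbb{F}}_p^\times$. Then there are fixed points $b_i$ of $f^{nmp^j}$ such that $m$ divides the least common multiple of the absolute ramification indices of the fields $K(b_i)$.} \medskip

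\noindent {\it Proof.} The given fixed point is simple, so it lifts to a fixed point of $f^n$ over a finite unramified extension $K'$ of $K$. Let $\mathcal{O}$ be the ring of integers of $K'$, and move the lifted point to $t=0$ by an element of $\textrm{PGL}_2(\mathcal{O})$. On the disc $v(t)>0$, the map $f^n$ is then given by a series
$$\gamma(t)=\lambda t+\cdots \in \mathcal{O}[[t]],$$
where $\lambda$ is a unit whose residue has order $m$. In particular $\gamma$ preserves valuations.

Let $\delta$ be the $mp^{j-1}$-th iterate of $\gamma$, and put $\mu=\delta'(0)$. For each $i$, the difference $\delta^{i}(\delta(t))-\delta^i(t)$ equals $\delta(t)-t$ times a series in $\mathcal{O}[[t]]$ with constant term $\mu^i$. Summing over $0 \le i<p$ gives
$$Q(t)=\frac{\delta^p(t)-t}{\delta(t)-t} \in \mathcal{O}[[t]], \qquad Q(0)=1+\mu+\cdots+\mu^{p-1}.$$
By (\ref{eq:j}), $v(Q(0))=1$. The reduction of $Q$ is nonzero, because no iterate of $\bar f$ is the identity. By the Weierstrass preparation theorem, $Q$ has finitely many roots in the disc. They are nonzero, and their valuations, taken with multiplicity, add up to $1$. All of them are fixed by $\delta^p=f^{nmp^j}$.

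Since $\gamma$ commutes with $\delta$, we have
$$\delta(\gamma(t))-\gamma(t)=\gamma(\delta(t))-\gamma(t)=(\delta(t)-t) \cdot (\textrm{a unit of } \mathcal{O}[[t]]),$$
and similarly for $\delta^p$. So $Q(\gamma(t))/Q(t)$ is a unit. Thus $\gamma$ permutes the roots of $Q$, preserving their multiplicities and valuations.

If $\gamma^l(b)=b$ for a root $b$, then dividing by $b$ and reducing shows that $\lambda^l$ has residue $1$. So every orbit of roots has length divisible by $m$. Choosing one root $b_i$ in each orbit, we obtain
$$1=m\sum_i l_i\,v(b_i)$$
with positive integers $l_i$. The denominator of $v(b_i)$ divides the absolute ramification index of $K'(b_i)$. Since $K'/K$ is unramified, this is also the index of the field generated over $K$ by the same point in the original coordinate. The lemma follows. $\square$ \bigskip

\noindent {\it Proof of Theorem 1.4.} By Theorem 1.2, the fixed points of $\bar f^n$ have at least $d^{n/4-3}/40-1$ different nonzero multipliers. At most $T^2$ elements of $\overline{\mathbb{F}}_p^\times$ have order at most $T$. So for large $n$ one of these multipliers has order $m \ge \kappa d^{n/8}>1$, and $m$ is prime to $p$. Lemma 6.1 gives the first assertion.

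Every prime power dividing $m$ divides the ramification index of one of the fields $K(b_i)$. The largest such prime power tends to infinity with $m$. Hence the tame ramification indices of individual periodic points are unbounded. For a non-exceptional function over a number field, Corollary 5.2 shows that this applies at all but finitely many primes. $\square$ \bigskip

\noindent {\bf Remark.} The completions above $p$ of all number fields of degree at most $D$ lie in one finite extension $K$ of $\mathbb{Q}_p$. If its residue field has $q$ elements, the tame ramification index of a finite abelian extension of $K$ divides $q-1$. So the compositum of all abelian extensions of these number fields has bounded tame ramification at $p$. For $D=2$ this compositum contains every periodic point of (\ref{eq:rr}). By Theorem 1.4 it omits infinitely many periodic points of every non-exceptional rational function of degree at least $2$ over a number field.

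\end{document}
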